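\documentclass[a4paper, 12pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[bookmarksnumbered]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\vol}{vol}

\title{Gordon's conjecture for four or more torsion-free
  factors\thanks{MSC 2020 Primary: 20E06, Secondary: 20E08, 20F06, 20F70}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Let $G=\prod^*_{\lambda\in\Lambda}G_\lambda$ be a free product of arbitrary
  torsion-free groups and let $r\in G$. Then, after discarding at most three
  factors, the free product of the remaining ones embeds in $G/\nc{r}$. In
  particular, a free product of four or more nontrivial torsion-free groups is
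  never the normal closure of one element.
\end{abstract}

\section{Introduction}

The \emph{weight} of a group is the least number of elements whose normal
closure is the whole group. We write $\prod^*$ and $\ast$ for free products and
$\nc{r}$ for the normal closure of $r$. A \emph{proper power} is an element
$u^m$ with $m\ge2$. If $G=\prod^*_{\lambda\in\Lambda}G_\lambda$, we put
$M_\alpha:=\prod^*_{\lambda\ne\alpha}G_\lambda$, and we say that $G_\alpha$
\emph{occurs} in $r$ if $r$ is not conjugate into $M_\alpha$.

Generation of free products is well understood through Grushko's Theorem, its
extension by Higgins~\cite{Higgins}, and Braun's theorem~\cite{Braun}, which
combines this extension with Kuro\v s's Theorem. For example, a free product of
$n$ nontrivial groups needs at least $n$ generators. Much less is known about
normal generation. The group $(\mathbb Z/2)\ast(\mathbb Z/3)$ has weight one,
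and Gordon conjectured that this cannot happen with three or more nontrivial
factors, see \cite[Conjecture~9.5]{Gordon} and \cite{CL}. Besides the recent
proof of Kervaire's conjecture, which treats an infinite cyclic factor
(see~\cite{OpenAI}), the principal results are the following.

\begin{theorem}[Howie~\cite{HowieSW}]
  A free product of three nontrivial cyclic groups has weight at least two.
\end{theorem}

\begin{theorem}[Chen and Lodha~\cite{CL}]\label{th:CL}
  Let $A$ and $B$ be left-orderable and let $r\in A\ast B$ not be conjugate
  into $A$. Then $A$ embeds in $(A\ast B)/\nc{r}$.
\end{theorem}

Theorem~\ref{th:CL} extends the Freiheitssatz of Brodski\u{\i}, Howie and Short
for locally indicable groups, and it solved Wiegold's problem on perfect groups.
It has long been expected to hold for all torsion-free groups; the case
$B=\mathbb Z$ is Levin's conjecture. We refer to~\cite{CL} for the history.

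However, these proofs need an order on the factors, and the conjectured lower
bound for the weight in terms of the first $\ell^2$-Betti number is false in
general~\cite{FL}. To our knowledge, no number $n$ was known such that all free
products of $n$ nontrivial torsion-free groups have weight at least two. We show
that $n=4$ suffices.

\begin{theorem}\label{th:main}
  Let $G=\prod^*_{\lambda\in\Lambda}G_\lambda$ be a free product of torsion-free
  groups and let $r\in G$. Then there is a set $\Lambda_0$ of at most three
  indices such that $\prod^*_{\lambda\notin\Lambda_0}G_\lambda$ embeds naturally
  in $G/\nc{r}$. In particular, $G$ has weight at least two if at least four
  factors are nontrivial.
\end{theorem}

Apart from two explicit kinds of relators, we obtain the full Freiheitssatz.

\begin{theorem}[Freiheitssatz]\label{th:frei}
  Let $G=\prod^*_{\lambda\in\Lambda}G_\lambda$ be a free product of torsion-free
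  groups. Suppose that $r\in G$ does not lie in the normal closure of three or
  fewer factors, and that its image in $G/\nc{G_\beta}$ is not a proper power
  for any $\beta$. Then $M_\alpha$ embeds naturally in $G/\nc{r}$ whenever
  $G_\alpha$ occurs in $r$.
\end{theorem}

We do not settle the weight problem for two or three factors, nor for factors
with torsion.

The idea is to replace $r$ by a subgroup $K\ni r$ whose Kuro\v s decomposition
has few factors. We choose $K$ by trading the number of these factors against
the size of the graph of $K$. This makes the overlaps between different copies
of the graph short. On the other hand, we show that all consequences of $r$ in
$K$ are long. Thus $K$ satisfies a small cancellation condition, although $r$
need not satisfy any.

Section~\ref{sec:fold} constructs $K$ and recalls the results on equations over
groups that we need. Section~\ref{sec:long} estimates the length of the
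consequences. In Section~\ref{sec:proof} we combine these into our main lemma
and deduce the two theorems.

\section{Folding method}\label{sec:fold}

We use a version of Stallings's folds~\cite{Stallings}. The device of choosing a
smallest graph among those of bounded rank goes back to Arzhantseva and
Ol'shanskii~\cite{AO}.

From now on $G=\prod^*_{\lambda\in\Lambda}G_\lambda$ is torsion-free. Let $T$ be
the tree whose vertices are the elements $g\in G$ and the cosets $gG_\lambda$,
with an edge of \emph{type} $\lambda$ between $g$ and $gG_\lambda$. The group
$G$ acts freely and transitively on the edges of each type, and the two ends of
an edge lie in different orbits.

Fix $w\in G$ which is neither a proper power nor conjugate into a factor, and
fix $\alpha$ such that $G_\alpha$ occurs in $w$. Let $|P|$ be the number of
edges of type $\alpha$ in a path $P$. For $g\in G$ let $|g|:=|P|$, where $P$ is
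a fundamental segment of the axis of $g$. We put $|g|:=0$ if $g$ fixes a vertex.

The translates of the axis $\ell_0$ of $w$ will be called \emph{lines}. The
stabilizer of $\ell_0$ is torsion-free and acts faithfully on $\ell_0$, so it is
$\langle w\rangle$. For a vertex or an edge $x$, let $L_x$ be the set of lines
containing $x$. The stabilizer $G_x$ acts freely on $L_x$ with finitely many
orbits. In particular, $L_e$ is finite for every edge $e$.

A \emph{system} $W$ is a $G$-invariant choice of an equivalence relation on
$L_e$ for every edge $e$. There are only finitely many systems. For a vertex $v$
we give $L_v$ the equivalence relation generated by those of the adjacent edges.
The pairs $(x,X)$, where $X$ is a class in $L_x$, are the vertices and edges of
a graph $\widetilde\Gamma(W)$. Its quotient $\Gamma(W)$ by $G$ is an image of
the circle $\langle w\rangle\backslash\ell_0$.

A class in $L_v$ is finite if and only if its stabilizer in $G_v$ is trivial.
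Let $q(W)$ and $\nu(W)$ be the numbers of orbits of vertices of
$\widetilde\Gamma(W)$ with trivial and with noncyclic stabilizer, respectively.
Let $\vol(W)$ be the number of edges of type $\alpha$ in $\Gamma(W)$, and put
\[
  c(W):=\#\{\text{edges of }\Gamma(W)\}-q(W).
\]
The \emph{trivial} system, whose classes are singletons, has $c=\nu=0$ and
$\vol=|w|$.

\begin{lemma}\label{le:merge}
  In a $G_v$-invariant equivalence relation on $L_v$, take two classes $X,X'$
  and identify $hX$ with $hX'$ for all $h\in G_v$. Then each of $q$ and $q-\nu$
  decreases by at most one. If $q$ decreases, then the edges joining $hX$ to
  $hX'$, one for each $h$, form a forest on the old classes.
\end{lemma}
\begin{proof}
Let $A$ and $A'$ be the stabilizers of $X$ and $X'$. If $X$ and $X'$ are in
different orbits, these orbits are replaced by one with stabilizer
$\langle A,A'\rangle$. If $X'=gX$, the new stabilizer is $\langle A,g\rangle$.
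An orbit contributes $1$, $0$ or $-1$ to $q-\nu$ according as its stabilizer is
trivial, infinite cyclic or noncyclic. The first claim follows.

If $q$ decreases, we may assume $A=1$. In the first case every translate of $X$
lies on just one edge. In the second case $g$ has infinite order, so the edges
form infinite paths.
\end{proof}

Suppose that two classes at an edge lie in the same class at one of its ends.
Uniting them equivariantly is a \emph{fold}. A fold removes one edge of
$\Gamma(W)$ and causes one identification at the other end. By
Lemma~\ref{le:merge}, it increases none of $c$, $c+\nu$ and $\vol$. After
finitely many folds we reach a \emph{folded} system, that is, one which admits
no fold.

If $W$ is folded, then $\widetilde\Gamma(W)\to T$ is an immersion, so it is
injective on components. Let $K$ be the stabilizer of the component which
contains the natural lift of $\ell_0$, and let $T_K$ be the image of this
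component in $T$. Then $w\in K$ and $\Gamma(W)=K\backslash T_K$. The classes at
$x$ are the sets $gK\ell_0\cap L_x$, one for each coset $gK$ with $x\in gT_K$.
The action on $T_K$ gives a Kuro\v s decomposition of $K$ into exactly $c(W)+1$
factors, each a nontrivial vertex stabilizer or an infinite cyclic group.
Collecting the cyclic factors, we obtain
\begin{equation}\label{eq:kurosh}
  K=A_1\ast\dots\ast A_\nu\ast F,\qquad \nu=\nu(W)\le c(W)+1,
\end{equation}
where $F$ is free and each $A_i$ is conjugate into some $G_\lambda$. If $W$ is
nontrivial, then $K$ properly contains $\langle w\rangle$, so it is not cyclic,
and it fixes no vertex. Hence $c(W)\ge1$. By folding, $c(W)\ge1$ holds for
every nontrivial system.

\begin{lemma}[Short overlaps]\label{le:overlap}
  Let $\mu>0$ and $\Phi:=\vol+\mu(c+\nu/2)$. There is a folded system which
  minimizes $\Phi$ and whose group $K$ satisfies $|P|<\mu$ for every path
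  $P\subseteq T_K\cap gT_K$ with $g\notin K$.
\end{lemma}
\begin{proof}
Among the folded systems minimizing $\Phi$, choose $W$ such that $\Gamma(W)$ has
the fewest edges. Suppose that $P\subseteq T_K\cap gT_K$, $g\notin K$ and
$|P|\ge\mu$.

Let $J$ be a subpath of $P$ with at least one edge. For a vertex or edge $y$ of
$T$ we define a multigraph $\Delta_y(J)$. Its vertices are the classes at $y$,
regarded as cosets of $K$. It has an edge $(h,x)$ between $hK$ and $hgK$
whenever $x$ is a vertex or edge of $J$ and $hx=y$. The components of these
graphs give the classes of a system $W_J$.

Call $J$ \emph{independent} if $\Delta_e(J)$ is a forest for every edge $e$. A
single edge is independent. If $J$ is independent and has $n$ edges, then
$\Gamma(W_J)$ has $n$ edges fewer than $\Gamma(W)$, and
$\vol(W_J)=\vol(W)-|J|$. The vertex classes of $W_J$ arise from $n+1$
identifications as in Lemma~\ref{le:merge}, one for each vertex of $J$. Hence
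each of $c$ and $c+\nu$ grows by at most one.

Choose an edge of $P$ such that both subpaths from it to the ends of $P$, this
edge included, have at least $\mu/2$ edges of type $\alpha$. Let $J$ be a
maximal independent subpath containing this edge, and let $u,u'$ be its ends.

If $u$ is not an end of $P$, let $e$ be the edge of $P$ beyond $u$. Then
$\Delta_e(J\cup e)$ contains a cycle through $(1,e)$. Replace each edge $(h,f)$
of this cycle by $(h,h^{-1}u)$. Since $h$ determines $f$, we obtain a cycle
$Z_u$ in $\Delta_u(J)$ through $(1,u)$. It has at most one edge of the form
$(h,u')$, because only one edge of $J\cup e$ contains $u'$. We define $Z_{u'}$
in the same way if $u'$ is not an end of $P$. There are three cases.

If $J=P$, then $\vol$ drops by at least $\mu$ and $c+\nu/2$ grows by at most
one.

If $J$ contains exactly one end of $P$, then $\vol$ drops by at least $\mu/2$.
One of the cycles $Z_u$, $Z_{u'}$ exists, so by Lemma~\ref{le:merge} some
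identification fails to decrease $q$. Thus $c$ does not grow, and $c+\nu/2$
grows by at most $1/2$.

Finally, suppose that $J$ contains neither end of $P$. If $Z_u$ has an edge
$(h,u')$, then the identification at $u'$ follows from the others, so neither
$c$ nor $c+\nu$ grows. Otherwise we perform the identification at $u'$ last. An
earlier identification fails to decrease $q$ because of $Z_u$, and the last one
fails because of $Z_{u'}$. So $c$ drops by at least one, while $c+\nu$ grows by
at most one. Either way $c+\nu/2$ does not grow.

In every case $\Phi(W_J)\le\Phi(W)$. Folding $W_J$ now contradicts the choice of
$W$.
\end{proof}

The next lemma is a form of graphical $C(6)$ small cancellation theory, compare
\cite{Gruber} and \cite[Chapter~V]{LS}. We include a proof because $K$ need not
act freely on $T$.

\begin{lemma}\label{le:sc}
  Let $K$ and $\mu$ be as in Lemma~\ref{le:overlap}. Let $N$ be a normal
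  subgroup of $K$ such that $|\gamma|\ge5\mu$ for all $1\ne\gamma\in N$. Then
  the normal closure of $N$ in $G$ meets $M_\alpha$ trivially.
\end{lemma}
\begin{proof}
Realize $G$ as the fundamental group of a star with a presentation complex of
$G_\lambda$ attached to the end of its $\lambda$th edge. The universal cover of
this space maps equivariantly onto $T$. Let $z$ be the midpoint of the
$\alpha$th edge.

Suppose that $1\ne g\in M_\alpha$ is a product of $n$ conjugates of elements of
$N$, with $n$ minimal. This gives a map from a disc $\Sigma$ with $n$ holes to
our space. We may assume that the map is transverse to $z$, that the outer
boundary avoids $z$, and that the holes read cyclically reduced words. Lift the
map to the universal covers. Label the lifts of the boundaries of the holes
equivariantly by cosets $aK$, so that the stabilizer of a lift labelled $aK$
maps into $aNa^{-1}$. Such a lift follows an axis contained in $aT_K$ and
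crosses each of its edges once.

Shrink the holes to points and ignore the circles in the preimage of $z$. The
arcs in this preimage form a nonempty plane graph $\Omega$, all of whose degrees
are at least $5\mu$. Call an arc \emph{internal} if a lift of it joins boundary
lifts with the same label. An internal arc must be a loop. Indeed, otherwise
cutting along it would unite two holes into one which still represents a
conjugate of an element of $N$.

If there are internal loops, choose an innermost one, call its vertex
\emph{special}, and discard everything outside this loop. In either case, take
an innermost component $\Omega'$ of the remaining graph. Its bounded faces are
discs without holes, so they lift to the universal cover of $\Sigma$. Only the
special vertex can meet internal arcs of $\Omega'$.

No bounded face is a monogon, as a boundary lift crosses no edge twice. A chain
of $t$ arcs separated by bigons lifts to $t$ arcs between the same two boundary
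lifts. If these arcs are not internal, we get a path with $t$ edges of type
$\alpha$ in $aT_K\cap a'T_K$, where $aK\ne a'K$. So $t<\mu$.

Replace every maximal chain by one edge. Now all bounded faces have at least
three sides, and all nonspecial vertices have degree at least six. The numbers
$n_0,n_1,n_2$ of vertices, edges and faces therefore satisfy
$2n_1\ge6(n_0-1)+1$ and $2n_1\ge3(n_2-1)+1$. Hence $n_0-n_1+n_2\le3/2$, contrary
to Euler's formula.
\end{proof}

We end this section with two known theorems on equations over groups.

\begin{theorem}[Nonsingular systems~\cite{OpenAI}]\label{th:nonsing}
  Let $A$ be a group, let $F$ be a finitely generated free group, and let
  $r_1,\dots,r_n\in A\ast F$ have linearly independent images in $F/[F,F]$. Then
  $A$ embeds in $(A\ast F)/\nc{r_1,\dots,r_n}$.
\end{theorem}

We apply it through the covering argument of Nitsche and Thom~\cite{NT}.

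\begin{corollary}\label{co:content}
  If $r\in A\ast F$ has nontrivial image in $F$, then $A$ embeds in
  $(A\ast F)/\nc{r}$.
\end{corollary}
\begin{proof}
Write the image as $u^k$, where $u$ is not a proper power. Let $F_1$ be the
normal closure of $u$ in $F$, and let $S\ni1$ be a transversal of $F_1$ in $F$.
The kernel of $A\ast F\to F/F_1$ is
$\bigl(\prod^*_{s\in S}sAs^{-1}\bigr)\ast F_1$, and $\nc{r}$ is the normal
closure in this kernel of the elements $srs^{-1}$. By Lyndon's Identity
Theorem~\cite{Lyndon}, the elements $sus^{-1}$ form a basis of
$F_1/[F_1,F_1]$. So Theorem~\ref{th:nonsing} applies to every finite set of the
relators $srs^{-1}$.
\end{proof}

\begin{theorem}[Unimodular equations]\label{th:uni}
  Let $A$ be torsion-free, let $r\in A\ast\langle x\rangle$ have exponent sum
  $\pm1$ in $x$, and put $\hat A:=(A\ast\langle x\rangle)/\nc{r}$. Then $A$
  embeds in $\hat A$ \textup{(Klyachko~\cite{Kl93})}, and $\hat A$ is
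  torsion-free \textup{(Forester and Rourke~\cite{FR})}. Moreover, $\hat A\ne A$
  unless $r$ is conjugate to $ax^{\pm1}$ with $a\in A$ \textup{(Cohen and
  Rourke~\cite{CR})}.
\end{theorem}

\section{Length of consequences}\label{sec:long}

As for one-relator groups~\cite{LWneg}, subgroups with two factors play a
special role. We call $w$ \emph{regular} if every folded system with $c=1$ has
$\nu=0$, so that its group is free. Let $p$ be the least value of $\vol$ on the
folded systems with $c=1$, and let $p:=\infty$ if there is no such system.

\begin{lemma}[Long consequences]\label{le:long}
  Let $w\in K\le G$, let $m\ge1$, and let $N$ be the normal closure of $w^m$ in
  $K$. Suppose that $N\cap\langle w\rangle=\langle w^m\rangle$ and that all
  vertex stabilizers in $N$ are cyclic. Let $1\ne\gamma\in N$.
  \begin{enumerate}
  \item If $m\ge2$, then $|\gamma|\ge2|w|$.
  \item If $m=1$ and $w$ is regular, then $|\gamma|\ge\min(|w|,2p)$.
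  \end{enumerate}
\end{lemma}

The proof adapts the principal partitions of a submodular
function~\cite{Narayanan} and the partition-connectivity of
hypergraphs~\cite{FKK}. Submodular functions on core graphs also appear
in~\cite{Shomroni}. Step~4 is the counting argument of Duncan and
Howie~\cite{DH} and Louder and Wilton~\cite{LWstack}, which we need only inside
a free subgroup.

\begin{proof}
\emph{Step 1: a finite graph.} Choose $n$ minimal such that a conjugate of
$\gamma$ lies in a subgroup $H$ generated by $n$ conjugates $r_1,\dots,r_n$ of
$w^m$, all conjugates being taken in $K$. We may assume $\gamma\in H$. Let
$\mathcal L$ consist of the $H$-translates of the axes of the $r_i$, and suppose
that it has $s$ orbits under $H$.

These orbits give $s$ circles, each covering $\langle w\rangle\backslash\ell_0$
with degree $m$. Let $C$ be their disjoint union, let $Y$ be the image of $C$ in
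$H\backslash T$, and put $d:=ms$. Let $c(Y)$ be the number of edges of $Y$ minus
the number of its vertices with trivial vertex group. The vertex groups are
cyclic, so $c(Y)+1$ is at most the rank of $H/[H,H]$. This group is generated by
$s$ elements, hence
\begin{equation}\label{eq:cY}
  c(Y)\le d/m-1.
\end{equation}

Let $\varphi$ be the number of edges of type $\alpha$ in $Y$ which $C$ crosses
exactly once. We claim that $|\gamma|\ge\varphi$. Such an edge gives a splitting
$H=H'\ast\langle r'\rangle$, where $r'$ is conjugate to some $r_i$ and $H'$ is
carried by the complement of the edge. Every $r_j$ is conjugate in $H$ either to
$(r')^{\pm1}$ or into $H'$. If $\gamma$ were conjugate into $H'$, the retraction
$H\to H'$ killing $r'$ would contradict the minimality of $n$. So $\gamma$ has
an axis whose image crosses the edge. This proves the claim, and it remains to
estimate $\varphi$.

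For $\omega=gH\in G/H$ put $\mathcal L_\omega:=g\mathcal L$. For a set $X$ of
lines, let $h(X)$ be the number of $\omega$ such that $\mathcal L_\omega$ meets
$X$. The vertices and edges of $C$ are the $G$-orbits of triples
$(x,\ell,\omega)$ with $\ell\in L_x\cap\mathcal L_\omega$, and those of $Y$ are
the orbits of the corresponding pairs $(x,\omega)$. In particular,
$h(\{\ell\})=d$ for every line $\ell$.

A \emph{cell} of a system $W$ is a triple $(x,X,\omega)$, where $X$ is a class
at $x$ which meets $\mathcal L_\omega$. The cell is \emph{finite} if
$X\cap\mathcal L_\omega$ is finite, and then its stabilizer is trivial. Let
$y(W)$ be the number of orbits of edge cells minus the number of orbits of
finite vertex cells.

\medskip
\emph{Step 2: a chain of systems.} For a finite family $\Pi$ of disjoint sets of
lines put
\[
  \sigma(\Pi):=\sum_\omega\max\bigl(0,\
  \#\{X\in\Pi : X\cap\mathcal L_\omega\ne\emptyset\}-1\bigr)\in[0,\infty].
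\]
If $\#\Pi\ge2$, the \emph{density} of $\Pi$ is $\sigma(\Pi)/(\#\Pi-1)$. When the
sets are finite, we have $\sigma(\Pi)=\sum_{X\in\Pi}h(X)-h(\bigcup\Pi)$.

Let $W_0$ be the trivial system. Given $W_{i-1}$, choose among all families of
classes at a common edge a family $\Pi_i$ of maximal density $k_i$. If $k_i>0$,
unite its members equivariantly to obtain $W_i$. The process ends with a system
$W_t$ which has no family of positive density. Put $k_{t+1}:=0$,
$c_i:=c(W_i)$ and $y_i:=y(W_i)$.

We have $k_1\ge k_2\ge\dotsb$. Indeed, a family of density greater than $k_i$ in
$W_i$ would give one in $W_{i-1}$, on replacing the new class, if it is present,
by the classes it was made of. Also $y_0=c_0=0$. In $W_t$ each
$\mathcal L_\omega$ meets at most one class at each edge, so the orbits of edge
cells are the edges of $Y$. Each vertex of $Y$ with trivial group yields at
least one orbit of finite cells. Thus $y_t\le c(Y)$.

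\medskip
\emph{Step 3: the inequality}
\begin{equation}\label{eq:step}
  y_i-y_{i-1}\ge k_i(c_i-c_{i-1}).
\end{equation}
Write $k=k_i$ in this step. The graph $\Gamma(W_i)$ has $\#\Pi_i-1$ edges fewer
than $\Gamma(W_{i-1})$, and the number of orbits of edge cells drops by
$k(\#\Pi_i-1)$. So it suffices to show that at each vertex $v$ the number of
orbits of finite cells drops by at least $k(q-q')$. Here $q$ and $q'$ count the
$G_v$-orbits of finite classes at $v$ in $W_{i-1}$ and $W_i$.

Call the classes of $W_{i-1}$ at $v$ \emph{points}. A finite nonempty set $S$ of
points is \emph{$k$-connected} if
\begin{equation}\label{eq:conn}
  \sigma(\Pi)\ge k(\#\Pi-1)\quad\text{for every partition $\Pi$ of $S$},
\end{equation}
where each part is regarded as a set of lines. The family $\Pi_i$ has density
$k$ and its subfamilies have density at most $k$, so its partitions satisfy the
inequality in~\eqref{eq:conn}. Therefore, for each translate of $\Pi_i$ at an
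edge adjacent to $v$, the points containing its members form a $k$-connected
set.

The union of two intersecting $k$-connected sets $S_1,S_2$ is $k$-connected. To
see this, let $\Pi$ be a partition of the union and let $\Pi'$ be its
restriction to $S_1$. Unite the parts of $\Pi$ which meet $S_1$ and restrict the
result to $S_2$, obtaining $\Pi''$. Then $\#\Pi-1=(\#\Pi'-1)+(\#\Pi''-1)$, and
$\sigma(\Pi)\ge\sigma(\Pi')+\sigma(\Pi'')$ holds term by term. Consequently,
every finite set of points in a class of $W_i$ lies in a $k$-connected set of
points of that class.

Call a cell $(v,X',\omega)$ of $W_i$ a \emph{block}, and say that it contains
the points $X\subseteq X'$ which meet $\mathcal L_\omega$. A finite point $X$
lies in exactly $h(X)$ blocks. For a $G_v$-invariant set $Q$ of finite points,
let $[Q]$ be its number of orbits, and let $\beta(Q)$ be the number of orbits of
finite blocks all of whose points lie in $Q$. Put
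\[
  \rho(Q):=\sum_{X\in G_v\backslash Q}h(X)-\beta(Q).
\]
Let $Q_1$ and $Q_2$ consist of the finite points lying in finite and in infinite
classes of $W_i$, respectively. A finite block containing an infinite point
contains a finite cell of $W_{i-1}$ belonging to that point. Hence the number of
orbits of finite cells drops by at least $\rho(Q_1)+\rho(Q_2)$. Applying
\eqref{eq:conn} to the partition of each finite class of $W_i$ into points, we
get $\rho(Q_1)\ge k([Q_1]-q')$. As $q=[Q_1]+[Q_2]$, we only have to prove
$\rho(Q_2)\ge k[Q_2]$.

Suppose that this fails. Choose a nonempty invariant $Q\subseteq Q_2$ with
$\kappa:=\rho(Q)/[Q]$ minimal, so that $\kappa<k$. Then
\[
  \beta(Q')\le\sum_{X\in G_v\backslash Q'}\bigl(h(X)-\kappa\bigr)
\]
for every invariant $Q'\subseteq Q$, with equality for $Q'=Q$. The group $G_v$
acts freely on finite points and finite blocks, and we apply the fractional form
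of Hall's marriage theorem to their orbits. It shows that each finite block $B$
with all points in $Q$ can distribute weights $\theta_B(X)\ge0$ of total $1$
among its points, so that every $X\in Q$ receives $h(X)-\kappa$ altogether. Put
$\theta_B:=0$ for the other blocks. Thus
\[
  \sum_{B\ni X}\bigl(1-\theta_B(X)\bigr)=\kappa\qquad(X\in Q).
\]

Let $S$ be a $k$-connected set within one class of $W_i$, and let
$a:=\#(S\cap Q)$. Partition $S$ into the individual points of $S\cap Q$ and, if
it is nonempty, the set $S\setminus Q$. A block $B$ contributes at most
$\sum_{X\in B\cap S\cap Q}(1-\theta_B(X))$ to the value of $\sigma$ on this
partition. Therefore $k(a-1)\le\kappa a$, which bounds $a$. But a class of $W_i$
containing a point of $Q$ has infinite stabilizer, so it contains infinitely
many points of $Q$. Hence $a$ can be arbitrarily large. This contradiction
proves~\eqref{eq:step}.

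Summation by parts now gives, for $0\le j\le t$,
\begin{equation}\label{eq:sum}
  c(Y)\ge y_j+\sum_{i=j+1}^t(k_i-k_{i+1})(c_i-c_j).
\end{equation}

\medskip
\emph{Step 4: systems with $c=1$.} For a class $X$ at an edge $e$, let
$\delta(X)$ be the number of $\omega$ with $\#(X\cap\mathcal L_\omega)=1$. We
show that if $w$ is regular and $c(W)=1$, then
\begin{equation}\label{eq:order}
  y(W)\ge d-\delta(X)/2\quad\text{whenever }\#X\ge2.
\end{equation}
Folding $W$ gives a folded system with $c=1$, whose group $K'$ is free. Choose a
bi-invariant order on $K'$, and order the lines $g\ell_0$ with $g\in K'$ as the
elements $gwg^{-1}$ are ordered. Transporting this order by $G$, we order all
classes of $W$ invariantly and compatibly with inclusion.

Mark a vertex or edge $(x,\ell,\omega)$ of $C$ if the cell $(x,X',\omega)$ with
$\ell\in X'$ is finite and $\ell$ is the greatest element of
$X'\cap\mathcal L_\omega$. Then $y(W)$ is the number of marked edges minus the
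number of marked vertices. Both edges at a marked vertex are marked. So if we
orient $C$, then $y(W)$ counts the marked edges whose terminal vertex is
unmarked.

Let $\ell^+$ and $\ell^-$ be the greatest and least elements of $X$, and let
$\delta^\pm$ be the number of $\omega$ with
$X\cap\mathcal L_\omega=\{\ell^\pm\}$. All $d$ edges $(e,\ell^+,\omega)$ of $C$
are marked, while $d-\delta^-$ of the edges $(e,\ell^-,\omega)$ are unmarked.
These two kinds of edges are the fibres over two different edges of
$\langle w\rangle\backslash\ell_0$, so they alternate along $C$. Hence
$y(W)\ge d-\delta^-$. The reverse order gives $y(W)\ge d-\delta^+$, and
\eqref{eq:order} follows from $\delta^++\delta^-\le\delta(X)$.

\medskip
\emph{Step 5: counting.} Let $j$ be the last index with $c_j\le1$, and put
$k:=k_{j+1}$. Since $c_i\ge1$ for $i\ge1$, the inequality~\eqref{eq:sum} for the
index $0$ gives
\begin{equation}\label{eq:k}
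  c(Y)\ge k_1+k.
\end{equation}

Fix an edge $e$ of type $\alpha$. Let $p_i:=\vol(W_i)$ be the number of classes
$X$ of $W_i$ at $e$, and let $E_i$ be the sum of $h(X)$ over these classes. Then
$p_0=|w|$, $E_0=d|w|$ and $E_{i-1}-E_i=k_i(p_{i-1}-p_i)$. Hence
\[
  E_0-E_j\le k_1(|w|-p_j),\qquad E_j-E_t\le kp_j.
\]
The sets $L_e\cap\mathcal L_\omega$ have total size $E_0$. Exactly $E_t$ of them
are nonempty, and exactly $\varphi$ of them are singletons. Thus
$\varphi\ge2E_t-E_0$, and with $b:=d-2k_1$ we obtain
\begin{equation}\label{eq:phi}
  \varphi\ge b\,|w|+2(k_1-k)\,p_j.
\end{equation}

If $m\ge2$, then \eqref{eq:cY} and \eqref{eq:k} give $b\ge2$, so
$\varphi\ge2|w|$.

Now let $m=1$ and let $w$ be regular. If $b\ge1$, then $\varphi\ge|w|$. Suppose
that $b<1$. By \eqref{eq:cY} and \eqref{eq:k} we have $k_1+k\le d-1$, that is,
$k_1-k\ge1-b>0$. Hence $j\ge1$, $c_j=1$ and $p_j\ge p$. If $b\ge0$, then
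\eqref{eq:phi} gives
\[
  \varphi\ge b\,|w|+(1-b)\,2p\ge\min(|w|,2p).
\]

Finally, let $b<0$. We claim that $\delta(X)\ge2k+2$ for every class $X$ of
$W_j$ at $e$. For a singleton this holds because $\delta(X)=d$ and
$k\le d-1-k_1<d/2-1$. For the other classes it follows from~\eqref{eq:order},
since \eqref{eq:sum} gives $y_j\le c(Y)-k\le d-1-k$. On the other hand, if
$\mathcal L_\omega$ meets $a\ge2$ of these classes, then $\omega$ contributes at
most $2(a-1)$ to $\sum_X\delta(X)$. Therefore
\[
  (2k+2)p_j\le\sum_X\delta(X)\le\varphi+2(E_j-E_t)\le\varphi+2kp_j,
\]
and so $\varphi\ge2p_j\ge2p$.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}

We first combine the two preceding sections.

\begin{lemma}[Main lemma]\label{le:main}
  Let $w\in G$ be neither a proper power nor conjugate into a factor, and let
  $G_\alpha$ occur in $w$.
  \begin{enumerate}
  \item If $w$ is regular, then $M_\alpha$ embeds in $G/\nc{w}$, or $w$ lies in
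    the normal closure of at most three factors.
  \item If $m\ge2$, then $M_\alpha$ embeds in $G/\nc{w^m}$, or $w$ lies in the
    normal closure of at most two factors.
  \end{enumerate}
\end{lemma}
\begin{proof}
In the first case put $m:=1$ and $5\mu:=\min(|w|,2p)$. In the second case put
$5\mu:=2|w|$. Let $W$ and $K$ be given by Lemma~\ref{le:overlap}, and write
$c=c(W)$ and $\nu=\nu(W)$.

In the first case, comparison with the trivial system and with the folded
systems having $c=1$ gives $\Phi(W)\le\min(|w|,p+\mu)\le5\mu$. Since
$\vol(W)>0$, it follows from~\eqref{eq:kurosh} that
\[
  \tfrac32\nu-1\le c+\tfrac12\nu<5.
\]
Hence $\nu\le3$. In the second case $\Phi(W)\le|w|=5\mu/2$, and the same
computation gives $\nu\le2$.

Consider the image $\bar w$ of $w$ in the factor $F$ of~\eqref{eq:kurosh}. If
$\bar w=1$, then $w$ lies in the normal closure of $A_1,\dots,A_\nu$, hence in
that of at most $\nu$ factors of $G$.

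Otherwise let $N$ be the normal closure of $w^m$ in $K$. By
Corollary~\ref{co:content}, $N$ meets every $A_i$ trivially, so all vertex
stabilizers in $N$ are cyclic. The element $\bar w$ has order $m$ in
$F/\nc{\bar w^m}$ by \cite[Theorem~IV.5.2]{LS}, so
$N\cap\langle w\rangle=\langle w^m\rangle$. Lemma~\ref{le:long} now gives
$|\gamma|\ge5\mu$ for all $1\ne\gamma\in N$. By Lemma~\ref{le:sc}, the group
$M_\alpha$ embeds in $G/\nc{w^m}$.
\end{proof}

A relator which is not regular can be shortened by enlarging one factor. This
leads to the Freiheitssatz.

\begin{proof}[Proof of Theorem~\ref{th:frei}]
We use induction on the translation length $\|r\|$ of $r$ in $T$, counting edges
of all types, and we treat all free products simultaneously. The hypotheses
imply that $w:=r$ is neither a proper power nor conjugate into a factor. If it
is regular, then Lemma~\ref{le:main} applies.

So let $W$ be a folded system with $c(W)=1$ and $\nu(W)\ge1$. Its group $K$ is
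not a free product of two vertex stabilizers, because $r$ does not lie in the
normal closure of two factors. Therefore $\Gamma(W)$ has exactly one vertex
$\bar v$ with nontrivial group $A$, this group is noncyclic, and $\Gamma(W)$ has
first Betti number one. All other vertices have degree at least two. So
$\Gamma(W)$ is a circle with a possibly trivial tail ending at $\bar v$.

After conjugating $r$, we may assume that $\bar v$ lifts to a vertex $v=G_\beta$
of $T_K$. The path which runs along the tail, once round the circle and back
lifts to a segment $[v,uv]$, where $K=A\ast\langle u\rangle$. Let $s$ be the
length of this segment.

We claim that $\|r\|\ge2s$. The circle $\langle r\rangle\backslash\ell_0$ can
backtrack in $\Gamma(W)$ only at $\bar v$, so it suffices to show that it passes
through $\bar v$ at least twice. Otherwise the class at $v$ is a single orbit
$A\ell$. Let $e$ and $f$ be the edges of $\ell$ at $v$. A line $a\ell\ne\ell$
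shares one of them only if $ae=f$ or $af=e$. This holds for at most one pair of
mutually inverse elements $a\in A$. As vertex classes are generated by edge
classes, $A$ would be cyclic. This proves the claim.

Write $r=R(u)$ with $R\in A\ast\langle x\rangle$, and let $\varepsilon$ be the
exponent sum of $x$ in $R$. Modulo $\nc{G_\beta}$ we have $r=u^\varepsilon$, so
the hypotheses force $\varepsilon=\pm1$. Since $\|r\|>s$, the word $R$ is not
conjugate to any $ax^{\pm1}$. By Theorem~\ref{th:uni}, the group
\[
  G'_\beta:=(G_\beta\ast\langle x\rangle)/\nc{R}
\]
is torsion-free and contains $G_\beta$, and $x\notin G_\beta$. Let $G'$ be
obtained from $G$ by replacing the factor $G_\beta$ by $G'_\beta$, and put
$r':=x^{-1}u$. The inclusion $G\to G'$ induces an isomorphism
\begin{equation}\label{eq:iso}
  G/\nc{r}\cong G'/\nc{r'}.
\end{equation}

Write $u=au_0a'$, where $a,a'\in G_\beta$ and the reduced word $u_0$ begins and
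ends outside $G_\beta$. Then $r'$ is conjugate to the cyclically reduced word
$(a'x^{-1}a)u_0$. So a fundamental segment of its axis has the same edge types
as $[v,uv]$, and $[v,uv]$ covers all of $\Gamma(W)$. Hence $\|r'\|=s<\|r\|$, and
the $\alpha$th factor occurs in $r'$.

It remains to check the two hypotheses for $r'$. If killing a set of factors of
$G'$ kills $r'$, then it kills $r$ by~\eqref{eq:iso}. So $r'$ does not lie in
the normal closure of three or fewer factors. Modulo $\nc{G'_\beta}$ we have
$r'=r^{\pm1}$, which is not a proper power. Modulo any other factor, $r'$ is not
conjugate into a factor, by what we have just shown. Its cyclically reduced form
then has exactly one syllable in $G'_\beta\setminus G_\beta$, so again it is not
a proper power.

By induction, the free product of the factors of $G'$ other than the $\alpha$th
embeds in the group~\eqref{eq:iso}. This free product contains $M_\alpha$.
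\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $r$ lies in the normal closure of at most three factors, we discard these,
and $G/\nc{r}$ retracts onto the free product of the others.

Suppose next that the image $\bar r$ of $r$ in $G/\nc{G_\beta}=M_\beta$ is a
proper power for some $\beta$. Then $\bar r$ is conjugate into a factor, or the
second part of Lemma~\ref{le:main} applies to it. In both cases, after
discarding at most two factors of $M_\beta$, the free product of the remaining
ones embeds in $M_\beta/\nc{\bar r}$. Hence it embeds in $G/\nc{r}$, and we have
discarded at most three factors of $G$.

In all other cases Theorem~\ref{th:frei} applies, and it suffices to discard one
factor.
\end{proof}

Theorem~\ref{th:nonsing} is quoted from a recent preprint, so we note that in
Theorem~\ref{th:main} it affects only the constant. Klyachko~\cite{Kl06} proved
Corollary~\ref{co:content} for torsion-free $A$ when the image of $r$ in $F$ is
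not a proper power. If we apply this to $w$ instead, the second alternative in
each part of Lemma~\ref{le:main} says only that $w$ becomes a proper power when
those factors are killed. Killing at most $3+2$ factors then leads to a relator
of exponent at least four, for which the Freiheitssatz is due to
Howie~\cite{HowiePow}. Together with the reduction~\eqref{eq:iso}, this gives
Theorem~\ref{th:main} with six in place of three.

\begin{thebibliography}{99}

\bibitem{AO} G.~N. Arzhantseva and A.~Yu. Ol'shanskii, \emph{The class of groups
  all of whose subgroups with lesser number of generators are free is generic},
  Math. Notes \textbf{59} (1996), 350--355.

\bibitem{Braun} G.~Braun, \emph{A proof of Higgins's conjecture}, Bull. Austral.
  Math. Soc. \textbf{70} (2004), 207--212.

\bibitem{CL} L.~Chen and Y.~Lodha, \emph{The Wiegold problem and free products
  of left-orderable groups}, arXiv:2510.26073.

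\bibitem{CR} M.~M. Cohen and C.~Rourke, \emph{The surjectivity problem for
  one-generator, one-relator extensions of torsion-free groups}, Geom. Topol.
  \textbf{5} (2001), 127--142.

\bibitem{DH} A.~J. Duncan and J.~Howie, \emph{The genus problem for one-relator
  products of locally indicable groups}, Math. Z. \textbf{208} (1991), 225--237.

\bibitem{FL} S.~P. Fisher and Y.~Lodha, \emph{A note on normal generation and
  the first $\ell^2$-Betti number}, arXiv:2608.25988.

\bibitem{FR} M.~Forester and C.~Rourke, \emph{Diagrams and the second homotopy
  group}, Comm. Anal. Geom. \textbf{13} (2005), 801--820.

\bibitem{FKK} A.~Frank, T.~Kir\'aly and M.~Kriesell, \emph{On decomposing a
  hypergraph into $k$ connected sub-hypergraphs}, Discrete Appl. Math.
  \textbf{131} (2003), 373--383.

\bibitem{Gordon} C.~McA. Gordon, \emph{Combinatorial methods in Dehn surgery},
  Lectures at Knots~'96, World Scientific, 1997, 263--290.

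\bibitem{Gruber} D.~Gruber, \emph{Groups with graphical $C(6)$ and $C(7)$ small
  cancellation presentations}, Trans. Amer. Math. Soc. \textbf{367} (2015),
  2051--2078.

\bibitem{Higgins} P.~J. Higgins, \emph{Notes on categories and groupoids}, Van
  Nostrand Reinhold, 1971.

\bibitem{HowiePow} J.~Howie, \emph{The quotient of a free product of groups by a
  single high-powered relator I, II}, Proc. London Math. Soc. \textbf{59}
  (1989), 507--540, and \textbf{61} (1990), 33--62.

\bibitem{HowieSW} J.~Howie, \emph{A proof of the Scott--Wiegold conjecture on
  free products of cyclic groups}, J. Pure Appl. Algebra \textbf{173} (2002),
  167--176.

\bibitem{Kl93} A.~A. Klyachko, \emph{A funny property of sphere and equations
  over groups}, Comm. Algebra \textbf{21} (1993), 2555--2575.

\bibitem{Kl06} A.~A. Klyachko, \emph{How to generalize known results on
  equations over groups}, Math. Notes \textbf{79} (2006), 377--386.

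\bibitem{LWstack} L.~Louder and H.~Wilton, \emph{Stackings and the $W$-cycles
  conjecture}, Canad. Math. Bull. \textbf{60} (2017), 604--612.

\bibitem{LWneg} L.~Louder and H.~Wilton, \emph{Negative immersions for
  one-relator groups}, Duke Math. J. \textbf{171} (2022), 547--594.

\bibitem{Lyndon} R.~C. Lyndon, \emph{Cohomology theory of groups with a single
  defining relation}, Ann. of Math. \textbf{52} (1950), 650--665.

\bibitem{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory},
  Springer, 1977.

\bibitem{Narayanan} H.~Narayanan, \emph{The principal lattice of partitions of a
  submodular function}, Linear Algebra Appl. \textbf{144} (1991), 179--216.

\bibitem{NT} M.~Nitsche and A.~Thom, \emph{Universal solvability of group
  equations}, J. Group Theory \textbf{25} (2022), 1--10.

\bibitem{OpenAI} OpenAI, \emph{Nonsingular systems of equations over arbitrary
  groups}, preprint, 5~October 2026, \texttt{github.com/openai/math}.

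\bibitem{Shomroni} Y.~Shomroni and N.~Ta~Shma, \emph{Probabilistic Hanna Neumann
  conjectures}, arXiv:2601.00053.

\bibitem{Stallings} J.~R. Stallings, \emph{Topology of finite graphs}, Invent.
  Math. \textbf{71} (1983), 551--565.

\end{thebibliography}

\end{document}
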